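\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\rr}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\hh}{\mathfrak h}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\coinf}{C_{\rm c}^\infty}
\newcommand{\sing}{\Lambda_{\rm sing}}
\newcommand{\af}{({\rm af})}
\newcommand{\nd}{({\rm nd})}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ein}{Ein}

\begin{document}
\title[Non-existence of stationary black hole end states]{Hadamard states at late times and non-existence of stationary black hole end states in semiclassical gravity}
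\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a quantized Klein-Gordon field of arbitrary mass on spacetimes that converge at late times to a stationary, asymptotically flat one. We assume that the limiting Killing field ceases to be timelike in a non-degenerate way, as it does at a non-extremal horizon or at an ergosurface. We prove that in no Hadamard state can the late time energy density be both locally bounded and $o(|x|^{-2})$ at infinity. We deduce that no solution of the semiclassical Einstein equations settles down to such a spacetime. The result is exact in $\hbar$ and requires no spatial symmetry, no rate of convergence and no choice of state.
\end{abstract}
\maketitle

\section{Introduction \& summary}

\subsection{Hadamard states at late times}
A basic question in Quantum Field Theory on curved spacetimes is whether a field can be in its vacuum state once the geometry has stopped changing. For the massive Klein-Gordon field on asymptotically static spacetimes, G\'erard and Wrochna \cite{GW} showed that there is an \emph{out} vacuum and that it is a Hadamard state, so that its stress-energy tensor is finite and smooth. In their setting the limiting Killing field is timelike everywhere. If a black hole has formed, Hawking \cite{Ha} predicted a very different behaviour: the field keeps radiating, and consequently the black hole cannot be the final state.

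The first half of this prediction has been established for test fields on explicit backgrounds, see e.g.\ \cite{FH,Ba,Haf,Dr}. The expected limit is the Unruh state, whose Hadamard property on Schwarzschild and Kerr spacetimes is the subject of \cite{DMP,GHW,HK}; see also \cite{Univ} for a recent physical discussion of its universality. These results do not reach the second half. Once the field acts back on the metric, the final geometry is unknown, the wave equation on it need be neither separable nor stable, and the state cannot be prescribed. In this paper we prove a statement that covers all states and a general class of geometries at once, and we use it to obtain the second half. \medskip

Let $M_0=\rr_t\times\Sigma$ be a four-dimensional manifold with a smooth, $t$-independent Lorentzian metric $g_0$ for which $dt$ is timelike. We assume \emph{asymptotic flatness}: an open subset of $\Sigma$ is identified with $\{x\in\rr^3:|x|>R_0\}$, and on this set
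\[
\af\qquad \p_x^\alpha(g_0-\eta)=O(|x|^{-\delta-|\alpha|}),\quad \alpha\in\mathbb N^3,
\]
where $\eta$ is the Minkowski metric and $0<\delta\le1$. We set $F=-g_0(\p_t,\p_t)$ and denote by $\cE\subset\Sigma$ the connected component of $\{F>0\}$ that contains all large $x$. Our only other hypothesis is that $\cE$ has a \emph{non-degenerate boundary point}:
\[
\nd\qquad \text{there exists }p\in\p\cE\text{ such that }dF(p)\neq0.
\]
If $\cE$ is bounded by a Killing horizon of $\p_t$, then $\nd$ says that the surface gravity is not identically zero. For a rotating black hole $p$ is a point of the ergosurface. In the equatorial plane of a Kerr-Newman black hole of mass $M$ and charge $e$ one has $F=1-2M/r+e^2/r^2$. Thus $\nd$ holds for all these black holes, extremal Kerr included, except extremal Reissner-Nordstr\"om. The condition is stable under uniformly $C^1$-small stationary perturbations. It also holds whenever $\Sigma$ is connected, $F$ vanishes somewhere and $0$ is a regular value of $F$.

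We say that globally hyperbolic spacetimes $(M_n,g_n)$ \emph{converge} to $(M_0,g_0)$ if:
\begin{itemize}
\item[-] open sets $\cO_n$ exhausting $M_0$ are identified with open subsets of $M_n$, in such a way that $t$ increases to the future and its level sets are acausal in $M_n$;
\item[-] $g_n\to g_0$ in $C^\infty$ on compact subsets of $M_0$.
\end{itemize}
The main example is a single spacetime that \emph{settles down} to $(M_0,g_0)$. By this we mean that it contains $(0,\infty)\times\Sigma$ with acausal slices and that $g(t+T_n,x)\to g_0$ for some sequence $T_n\to+\infty$.

We consider the real, minimally coupled Klein-Gordon field of mass $m\ge0$. Given Hadamard states $\omega_n$ on $(M_n,g_n)$, we denote by $\rho_n=\langle T_{\mu\nu}\rangle_{\omega_n}e_0^\mu e_0^\nu$ the renormalized energy density, $e_0$ being the future unit normal to the level sets of $t$. Our first result is the following.

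\begin{theorem}\label{thm1}
Assume $\af$, $\nd$. Let $(M_n,g_n)$ converge to $(M_0,g_0)$ and let $\omega_n$ be arbitrary Hadamard states. Suppose that $\varrho\ge0$ is a continuous function on $\Sigma$ such that
\begin{equation}\label{eq:major}
\limsup_{n\to\infty}\int\chi^2\rho_n\,d{\rm vol}_{g_0}\le\int\chi^2\varrho\,d{\rm vol}_{g_0}\quad\text{for all }\chi\in\coinf(M_0;\rr).
\end{equation}
Then
\[
\liminf_{R\to\infty}\frac1R\int_{R<|x|<2R}\varrho\,dx>0.
\]
\end{theorem}

The rate $|x|^{-2}$ is that of a steady flux of radiation. The alternative in the theorem is familiar on Schwarzschild spacetime \cite{Ca}: the Boulware state is empty at infinity but singular at the horizon, whereas the Unruh state is regular at the future horizon and has energy density of order $|x|^{-2}$. Theorem \ref{thm1} shows that no state escapes this alternative. In particular, under $\nd$ no Hadamard state plays the role of the \emph{out} vacuum of \cite{GW}.

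\subsection{The semiclassical Einstein equations}
By a \emph{solution of the semiclassical Einstein equations} we mean a globally hyperbolic spacetime $(M,g)$ and a Hadamard state $\omega$ on it such that
\begin{equation}\label{eq:SEE}
\Ein(g)=8\pi\big(\hbar\langle T\rangle_\omega+T^{\rm cl}\big).
\end{equation}
Here $\Ein(g)$ is the Einstein tensor. The tensor $T^{\rm cl}$ describes any classical matter and is only required to satisfy the weak energy condition. The constants $\hbar>0$ and $m\ge0$ are arbitrary but fixed. So are the renormalization constants, which in particular allow for fourth order curvature terms; we only require that Minkowski space with its vacuum is a solution. Our main result can be stated as follows.

\begin{theorem}\label{thm2}
Assume $\af$, $\nd$. Then no sequence of solutions of \eqref{eq:SEE} converges to $(M_0,g_0)$. In particular, no solution of \eqref{eq:SEE} settles down to $(M_0,g_0)$.
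\end{theorem}

Thus, if a solution settles down to a stationary, asymptotically flat spacetime, then $\p_t$ is timelike up to the boundary of the outer region, and its squared norm vanishes there to second order. This excludes non-extremal black holes, rotating Kerr-Newman black holes, and all their small quantum deformations. Since the theorem allows sequences of different solutions, it also gives a bound on the lifetime which does not depend on the state or on the past.

\begin{corollary}\label{cor}
Assume $\af$, $\nd$. There exist a relatively compact open set $\cO\subset M_0$, $k\in\mathbb N$ and $\varepsilon>0$ such that no solution of \eqref{eq:SEE} contains $\cO$, with acausal slices, and satisfies $\|g-g_0\|_{C^k(\cO)}<\varepsilon$.
\end{corollary}

The closest earlier results known to us are the following. In two dimensions the statement can be read off from the conservation law and the trace anomaly, as observed by Christensen and Fulling \cite{CF}. In four dimensions these identities do not suffice: holographic computations for strongly coupled fields produce stress-energy tensors on Schwarzschild spacetime that are regular at the horizon and decay like $|x|^{-5}$ \cite{FLW}. Kay and Wald \cite{KW} proved that on Kerr spacetime there is no stationary state that is Hadamard across the whole bifurcate horizon. This does not exclude the Unruh state and says nothing about decay. Back-reaction on black holes has been studied in spherical symmetry, using anomaly-induced actions \cite{BSS} or an additional energy condition on the state \cite{MPRZ}. We are not aware of a previous theorem that excludes black hole end states for the exact equations \eqref{eq:SEE}.

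Let us also say what is not proved. Our argument is by contradiction and gives no evaporation rate. It does not address the existence of solutions of \eqref{eq:SEE}, for which see \cite{MPS} and the linearized analysis in \cite{GMMPS}. It uses minimal coupling, and it leaves open the degenerate case.

\subsection{Outline of proofs}

\subsubsection{From decay to a spectrum condition}
The starting point is the identity behind the quantum energy inequalities of Fewster \cite{Fe} and Fewster and Smith \cite{FS}. It expresses the smeared energy density as the squared norm of the negative frequency part of the field, minus a geometric term. We keep the positive term instead of discarding it. This gives enough compactness to extract from the $\omega_n$ a stationary limit of finite local energy; a related passage from energy inequalities to equilibrium states appears in \cite{FV}.

At distance $R$ we show that the geometric term is $o(R^{-2})$ per unit volume. If Theorem \ref{thm1} fails, the modes of the limit with frequency below $-m$ are therefore $o(|x|^{-1})$ on average. By a Rellich type theorem and unique continuation they vanish in all of $\cE$. The strategy of propagating smallness from infinity up to an ergoregion was used by Moschidis \cite{Mos} in his proof of the classical ergosphere instability.

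\subsubsection{The Unruh effect at the boundary}
We then blow up the spacetime at $p$ by a Penrose limit \cite{Pe}. The limit is flat, and $\p_t$ becomes a non-inertial Killing field: a boost if $p$ lies on a horizon, and the generator of Letaw's cusped motion \cite{Le} if $p$ lies on a timelike ergosurface. Finite energy forces the state to converge to the Minkowski vacuum. The use of scaling limits at horizons goes back to \cite{HNS,FH}; what is needed here is a version for states that are not known to be Hadamard. Along non-inertial orbits of these two types the vacuum has arbitrarily negative frequencies, which contradicts the spectrum condition. No decay estimate for the wave equation is used.

\subsection{Plan of the paper}
In Sect.~\ref{sec2} we fix the terminology and prove the energy identity. The stationary limit is constructed in Sect.~\ref{sec3}. In Sect.~\ref{sec4} we derive the spectrum condition, and in Sect.~\ref{sec5} we show that it is incompatible with $\nd$. The theorems are proved in Sect.~\ref{sec6}. Two auxiliary proofs are deferred to Appendix~\ref{app}.

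\section{Preliminaries}\label{sec2}

\subsection{Notation}
The signature is $(-,+,+,+)$ and $\langle\lambda\rangle=(1+\lambda^2)^{1/2}$. All metrics below come with the time function $t$. We denote by $e_0,\dots,e_3$ the orthonormal frame formed by the unit normal to its level sets and the Gram-Schmidt orthonormalization of local coordinate fields on $\Sigma$.

A \emph{diamond} is the domain of dependence $\cU$ of a coordinate ball in a level set of $t$, such that $\overline{\cU}$ is compact and lies in a geodesically convex chart. If the level set is acausal, then $\cU$ is causally convex. A \emph{timelike box} is a coordinate box contained in a diamond, with coordinates $(s,w)\in\rr\times\rr^3$ such that $\p_s$ is future directed and timelike.

In a timelike box we set $\Pi_\pm=\one_{\rr_\pm}(-\ii\p_s)$. Both transposition and complex conjugation exchange $\Pi_+$ and $\Pi_-$. If $\Psi$ is a distribution with values in a Hilbert space, we write $\Psi[f]=\int f\Psi\,ds\,dw$. For a cutoff $\chi$ one has
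\begin{equation}\label{eq:HS}
\|\Pi_-\chi\Psi\|^2_{L^2}=\sup\sum_j\big\|\Psi[\chi\Pi_+f_j]\big\|^2,
\end{equation}
where the supremum is over finite $L^2$-orthonormal families of test functions.

\subsection{States and their two-point functions}
Let $P=-\Box_g+m^2$ and let $G$ be its advanced minus its retarded propagator. Given a state with GNS vector $\Omega$, the vector-valued distribution $\Phi(y)=\phi(y)\Omega$ solves $P\Phi=0$. Its two-point function $\Lambda(y,y')=\langle\Phi(y),\Phi(y')\rangle$ satisfies
\begin{equation}\label{eq:CCR}
\Lambda(y,y')-\Lambda(y',y)=\ii G(y,y').
\end{equation}
With these conventions the Minkowski vacuum $\Phi$ contains only the frequencies $e^{\ii\sigma t}$ with $\sigma\ge m$.

If the state is Hadamard \cite{KW,Ra}, then on each diamond
\begin{equation}\label{eq:Had}
\Lambda=\sing+W,\qquad \sing=\frac{U}{4\pi^2\Gamma_+}+V\log\Gamma_+,\qquad W\in C^4.
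\end{equation}
Here $\Gamma$ is the signed squared geodesic distance, $\Gamma_+=\Gamma+\ii0(t-t')$, $U$ is the square root of the van Vleck determinant, and $V$ is the Hadamard series truncated at a fixed, large order. Hadamard states exist on every globally hyperbolic spacetime \cite{FNW}.

Denoting by $e_4$ the multiplication by $m$, the energy density is \cite{Mo,HW}
\[
\rho=\frac12\sum_{a=0}^4(e_a\otimes e_a)W\big|_{y=y'}+C(e_0,e_0).
\]
The tensor $C$ is a fixed polynomial of scaling dimension four in $m^2$, the curvature and its derivatives. It contains the renormalization constants. We assume throughout that $\rho=0$ in the Minkowski vacuum.

\subsection{The energy identity}
The next proposition is essentially contained in \cite{Fe,FS}.

\begin{proposition}\label{prop:id}
Let $\chi$ be a real test function in a timelike box. There is a number $Q(g,m,\chi)$, depending only on the geometry of the diamond, such that in every Hadamard state
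\begin{equation}\label{eq:id}
\sum_{a=0}^4\|\Pi_-\chi e_a\Phi\|^2_{L^2}=\int\chi^2\rho\,ds\,dw+Q(g,m,\chi).
\end{equation}
\end{proposition}

\begin{proof}
Let $Z=\frac12(\sing+\sing^{\rm t}+\ii G)$, where ${\rm t}$ denotes transposition. By \eqref{eq:CCR}, $S=\Lambda-Z$ is the symmetric part of $W$. For $K=\Lambda,Z,S$ we set
\[
\widehat K_a(\sigma)=\int e^{\ii\sigma(s-s')}\chi(s,w)\chi(s',w)\big((e_a\otimes e_a)K\big)(s,w;s',w)\,ds\,ds'\,dw.
\]
The restriction to $w=w'$ is well defined because the lines $w={\rm const}$ are timelike. The function $\widehat S_a$ is even and integrable, so Fourier inversion gives
\[
\frac12\int\chi^2(e_a\otimes e_a)W\big|_{y=y'}\,ds\,dw=\frac1{2\pi}\int_{-\infty}^0\widehat S_a\,d\sigma.
\]
By Plancherel's theorem, $\frac1{2\pi}\int_{-\infty}^0\widehat\Lambda_a\,d\sigma=\|\Pi_-\chi e_a\Phi\|^2_{L^2}$. This proves \eqref{eq:id} with
\begin{equation}\label{eq:Q}
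Q=\frac1{2\pi}\sum_{a=0}^4\int_{-\infty}^0\widehat Z_a\,d\sigma-\int\chi^2C(e_0,e_0)\,ds\,dw.
\end{equation}
The convergence of the integral is checked in Subsect.~\ref{appQ}.
\end{proof}

\begin{lemma}\label{lem:Q}
There is $k\in\mathbb N$ with the following property. Let $\chi$ be a real test function in a timelike box for a metric $g_*$. Then for all smooth $g,g'$ that are sufficiently $C^k$-close to $g_*$ near the closure of the diamond, and all $m\ge0$,
\[
|Q(g,m,\chi)-Q(g',m,\chi)|\le c\langle m\rangle^k\|g-g'\|_{C^k},
\]
where $c$ is independent of $g,g',m$.
\end{lemma}

Lemma \ref{lem:Q} is proved in Subsect.~\ref{appQ}.

\section{The stationary limit}\label{sec3}

From now on we are given $(M_n,g_n,\omega_n)$ and $\varrho$ as in Theorem \ref{thm1}. If $m=0$ the energy controls only the gradient of the field, so we work with the one-forms $A^{(n)}=d\Phi_n$. For a vector-valued one-form $A$ we write $A_a=A_\mu e_a^\mu$. If $X$ is a test vector density, we write $A[X]=\int X^\mu A_\mu$.

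\begin{proposition}\label{prop:lim}
There exist a separable Hilbert space $\hh$, a selfadjoint operator $H$ on $\hh$ and an $\hh$-valued distributional one-form $A$ on $M_0$ such that:
\begin{enumerate}
\item $A(t+s,x)=e^{\ii sH}A(t,x)$;
\item $dA=0$ and $d\dv_{g_0}A=m^2A$;
\item if $X$ is supported in a diamond with commutator function $G_0$, then
\[
\|A[X]\|^2-\|A[\overline X]\|^2=\ii G_0(\dv\overline X,\dv X);
\]
\item for each real test function $\chi$ in a timelike box,
\[
\sum_{a=0}^3\|\Pi_-\chi A_a\|^2_{L^2}\le\int\chi^2\varrho\,ds\,dw+Q(g_0,m,\chi).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a timelike box for $g_0$ and a real test function $\chi$ in it. For large $n$, a neighbourhood of the support of $\chi$ lies in a diamond for $g_n$ which is causally convex in $M_n$. Note that \eqref{eq:major} holds with $d{\rm vol}_{g_0}$ replaced by any smooth positive density, since its square root can be absorbed in $\chi$. Hence Prop.~\ref{prop:id} and Lemma \ref{lem:Q} give
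\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\sum_{a=0}^3\|\Pi_-\chi A^{(n)}_a\|^2_{L^2}\le\int\chi^2\varrho\,ds\,dw+Q(g_0,m,\chi).
\end{equation}

Let $f$ be a test function supported where $\chi=1$. Then $f=f_++f_-$ with $f_\pm=\chi\Pi_\pm f$, and $\overline{f_-}=\chi\Pi_+\overline f$. By \eqref{eq:HS} and \eqref{eq:limsup},
\[
\|A^{(n)}_a[f_+]\|+\|A^{(n)}_a[\overline{f_-}]\|\le c\|f\|_{L^2}.
\]
By \eqref{eq:CCR} and local energy estimates for the commutator function,
\[
\|A^{(n)}_a[f_-]\|^2\le\|A^{(n)}_a[\overline{f_-}]\|^2+c\|f\|^2_{H^1}.
\]
Therefore $\|A^{(n)}_a[f]\|\le c\|f\|_{H^1}$ for large $n$. The constant $c$ can be kept unchanged when the box is translated in $t$, although how large $n$ must be depends on the translation.

By a partition of unity and the Cauchy-Schwarz inequality, the covariances $\langle A^{(n)}_\mu(y),A^{(n)}_\nu(y')\rangle$ are bounded as distributions on compact subsets of $M_0\times M_0$. A subsequence converges to a covariance $\Lambda_{\mu\nu}$ of positive type, whose time translates form a bounded set of distributions.

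Properties (2)--(4) can be phrased in terms of covariances, and they hold for $\Lambda_{\mu\nu}$. For (2) and (3) this follows from $g_n\to g_0$. For (4) it follows from \eqref{eq:limsup} and \eqref{eq:HS}, the latter being a supremum of continuous linear functionals of the covariance.

These properties define a closed, convex set of covariances which is invariant under time translations. Any limit point, as $T\to\infty$, of the averages
\[
\frac1{2T}\int_{-T}^T\Lambda_{\mu\nu}(t+s,x;t'+s,x')\,ds
\]
belongs to this set and is translation invariant. We let $\hh$ be the completion of the test vector densities for this limit, modulo null vectors. Time translations act on $\hh$ as a strongly continuous unitary group, which defines $H$.
\end{proof}

By (1) and (2), the component $A_t=A_\mu\p_t^\mu$ satisfies
\begin{equation}\label{eq:At}
dA_t=\p_tA=\ii HA,\qquad (-\Box_{g_0}+m^2)A_t=0.
\end{equation}

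\section{The spectrum condition}\label{sec4}

\subsection{The geometric term at large distances}
In the asymptotic region we use the timelike boxes with $(s,w)=(t,x)$. We fix non-zero real functions $\beta\in\coinf(\rr)$, $\zeta\in\coinf(\rr^3)$, and for $R<|x_0|<2R$ we set
\[
\chi_{x_0}(t,x)=\beta(t/\ell)\,\zeta\big((x-x_0)/\ell\big).
\]

\begin{lemma}\label{lem:far}
Assume $\af$. There is $0<\theta<1$ such that for $\ell=R^\theta$ one has
\[
Q(g_0,m,\chi_{x_0})=o(\ell^4R^{-2})
\]
as $R\to\infty$, uniformly in $x_0$.
\end{lemma}

\begin{proof}
Let $y_0=(0,x_0)$. Let $g'$ be the pull-back of the constant metric $g_0(y_0)$ by the quadratic change of coordinates that agrees to second order with the normal coordinates of $g_0$ at $y_0$. Then $g'$ is flat and agrees with $g_0$ to first order at $y_0$. By $\af$ and Taylor's formula,
\[
|\p^\alpha(g_0-g')|\le c_\alpha\ell^{2-|\alpha|}R^{-2-\delta}\quad\text{for }|y-y_0|=O(\ell).
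\]

We rescale the coordinates $y-y_0$ by $\ell^{-1}$, the metrics by $\ell^{-2}$, the field by $\ell$ and the mass by $\ell$. The terms in \eqref{eq:id} are unchanged, except that the logarithm in \eqref{eq:Had} replaces $C$ by $C+(\log\ell)C'$, with $C'$ of the same type as $C$. After rescaling, $\chi_{x_0}$ is a fixed function and the mass is $m\ell$. Both metrics tend to $\eta$, and they differ by $O(\ell^2R^{-2-\delta})$ in $C^k$. By Lemma \ref{lem:Q},
\begin{equation}\label{eq:far1}
|Q(g_0,m,\chi_{x_0})-Q(g',m,\chi_{x_0})|\le c\langle m\ell\rangle^k\ell^2R^{-2-\delta}\log\ell.
\end{equation}

To estimate $Q(g',m,\chi_{x_0})$ we apply \eqref{eq:id} to the Minkowski vacuum of $g'$, for which $\rho=0$. In the rescaled variables this gives
\[
Q(g',m,\chi_{x_0})=\sum_{a=0}^4\int_{\rr^3}\big\|\Pi_-\beta\zeta\,e_ae^{\ii\varphi_\xi}\big\|^2_{L^2}\,\frac{d\xi}{2(2\pi)^3\omega_\xi},\qquad\omega_\xi=(|\xi|^2+m^2\ell^2)^{1/2},
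\]
where $e^{\ii\varphi_\xi}$ are the positive frequency plane waves of $g'$. The inertial coordinates of $g'$ are $C^\infty$-close to the rescaled ones. Hence $\p_t\varphi_\xi\ge\omega_\xi/2$ and $|\p^\alpha\varphi_\xi|\le c_\alpha\omega_\xi$. By non-stationary phase in $t$, the integrand decays rapidly in $\omega_\xi$, so
\begin{equation}\label{eq:far2}
Q(g',m,\chi_{x_0})=O(\langle m\ell\rangle^{-j})\quad\text{for all }j.
\end{equation}
Both \eqref{eq:far1} and \eqref{eq:far2} are $o(\ell^4R^{-2})$ if we take $\theta=2/3$ for $m=0$, and $\theta=\delta/(2k)$ for $m>0$.
\end{proof}

\subsection{Vanishing of the negative frequencies}
Where $F>0$, the function $e^{\ii\sigma t}u(x)$ solves the Klein-Gordon equation for $g_0$ iff
\begin{equation}\label{eq:ell}
-(\p_j-\ii\sigma b_j)\,|g_0|^{1/2}g_0^{jl}\,(\p_l-\ii\sigma b_l)u+|g_0|^{1/2}(m^2-\sigma^2F^{-1})u=0,
\end{equation}
where $b_j=(g_0)_{tj}/(g_0)_{tt}$. This equation is elliptic on $\cE$. We need the following form of Rellich's theorem, which is proved in Subsect.~\ref{appR}.

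\begin{lemma}\label{lem:Rel}
Assume $\af$ and $|\sigma|>m$. If $u$ solves \eqref{eq:ell} on $\cE$ and
\[
\liminf_{R\to\infty}\frac1R\int_{4R/3<|x|<5R/3}|u|^2\,dx=0,
\]
then $u=0$ on $\cE$.
\end{lemma}

\begin{proposition}\label{prop:spec}
Assume $\af$, and suppose that $\liminf_{R\to\infty}R^{-1}\int_{R<|x|<2R}\varrho\,dx=0$. Then $\one_{(-\infty,-m)}(H)A=0$ on $\rr\times\cE$.
\end{proposition}

\begin{proof}
Let $I\subset(-\infty,-m)$ be a compact interval and let $A^I=\one_I(H)A$. By \eqref{eq:At} and elliptic regularity, $A^I$ is smooth on $\rr\times\cE$. Since $|\hat\beta|$ is even, for $\sigma<0$ at least half of the squared norm of $\beta(t/\ell)e^{\ii\sigma t}$ lies at negative frequencies. Hence, by the spectral theorem,
\[
\|\Pi_-\chi_{x_0}A_a\|^2_{L^2}\ge\|\Pi_-\chi_{x_0}A^I_a\|^2_{L^2}\ge\frac12\int\chi_{x_0}^2\,\|A^I_a(0,x)\|^2\,dt\,dx.
\]
We sum over $a$, apply Prop.~\ref{prop:lim} (4) and Lemma \ref{lem:far}, and integrate over $5R/4<|x_0|<7R/4$. Since $\ell=o(R)$, after division by $\ell^4$ we obtain
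\begin{equation}\label{eq:shell}
\int_{4R/3<|x|<5R/3}\|A^I_t(0,x)\|^2\,dx\le c\int_{R<|x|<2R}\varrho\,dx+o(R).
\end{equation}

Let $\hh=\int^\oplus\hh_\sigma\,d\mu(\sigma)$ diagonalize $H$, and let $u_\sigma(x)\in\hh_\sigma$ be the components of $A_t^I(0,x)$. By \eqref{eq:At}, $u_\sigma$ solves \eqref{eq:ell} on $\cE$ for $\mu$-almost all $\sigma\in I$. By \eqref{eq:shell} and Fatou's lemma, for $\mu$-almost all $\sigma$ each scalar component of $u_\sigma$ satisfies the hypothesis of Lemma \ref{lem:Rel}. Thus $A_t^I=0$ on $\rr\times\cE$. Since $\ii HA^I=dA^I_t$ and $0\notin I$, it follows that $A^I=0$ there.
\end{proof}

\section{The Unruh effect at the boundary of $\cE$}\label{sec5}

In this section we prove the following result, which uses only the local geometry near $p$.

\begin{proposition}\label{prop:Unruh}
Assume $\nd$ and let $A$ be as in Prop.~\ref{prop:lim}. Then $\one_{(-\infty,-m)}(H)A$ does not vanish identically on $\rr\times\cE$.
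\end{proposition}

\subsection{Reduction to two model cases}
Near $p$ the set $\{F=0\}$ is a smooth surface and $\{F>0\}$ is connected. Hence, near $p$, the latter set coincides with $\cE$. On $\{F=0\}$ the one-form $\vartheta=g_0(\p_t,\cdot)$ annihilates $\p_t$, so it defines a non-zero covector on $\Sigma$. After moving $p$ along $\{F=0\}$ if necessary, we are in one of two cases:
\begin{itemize}
\item[(a)] $dF$ and $\vartheta$ are linearly independent at $p$ (a timelike ergosurface);
\item[(b)] $dF$ and $\vartheta$ are proportional at all points of $\{F=0\}$ near $p$ (a Killing horizon).
\end{itemize}

The metric is positive definite on $\p_t^\perp/\p_t$ at $p$. We can therefore choose coordinates $(x_1,x_2,z)$ on $\Sigma$, centered at $p$, such that $dz=-\vartheta$ and $g_0(\p_{x_i},\p_{x_j})=\delta_{ij}$ at $p$, and such that
\[
F=2\kappa x_1\ \text{ in case (a)},\qquad F=2\kappa z\ \text{ in case (b)},
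\]
for some constant $\kappa\neq0$. In the rest of this section $x=(x_1,x_2)$. At $p$ we have $(g_0)_{tz}=-1$ and $(g_0)_{tx_i}=0$. In case (b), moreover, $(g_0)_{tx_i}=O(z)$.

Replacing the coordinate $t$ by $t-\lambda z$ changes $\p_z$ to $\p_z+\lambda\p_t$ and preserves these properties. For large $\lambda$ the new field $\p_z$ is future directed and timelike near the origin. We thus obtain a timelike box with $s=z$ and $w=(t,x)$, and we fix a real test function $\chi$ in it which equals $1$ near the origin.

For $0<\epsilon\le1$ we introduce the dilations
\[
\Xi_\epsilon(t,x,z)=(\tau t,\ \ell x,\ \ell^2\tau^{-1}z),\qquad
(\tau,\ell)=\begin{cases}(\epsilon,\epsilon^2)&\text{in case (a)},\\ (1,\epsilon)&\text{in case (b)}.\end{cases}
\]
In both cases $\ell/\tau=\epsilon$. The metric $g_\epsilon=\ell^{-2}\Xi_\epsilon^*g_0$ is obtained by composing the coefficients of $g_0$ with $\Xi_\epsilon$ and multiplying the $tt$, $tx$, $xz$ and $zz$ coefficients by $\epsilon^{-2}$, $\epsilon^{-1}$, $\epsilon$ and $\epsilon^2$ respectively. Since $(g_0)_{tx_i}\circ\Xi_\epsilon=O(\epsilon^2)$, it follows that in $C^\infty$ near the origin
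\begin{equation}\label{eq:Pen}
g_\epsilon\to g_\flat=-2\,dt\,dz+|dx|^2-F\,dt^2\quad\text{as }\epsilon\to0.
\end{equation}
The limit is flat. Indeed $g_\flat=-2\,dT\,dZ+|dX|^2$, where
\begin{equation}\label{eq:flat}
\begin{aligned}
&\text{(a)}\quad T=t,\qquad Z=z+\kappa tx_1+\tfrac16\kappa^2t^3,\qquad X=(x_1+\tfrac12\kappa t^2,\,x_2),\\
&\text{(b)}\quad T=-\kappa^{-1}e^{-\kappa t},\qquad Z=e^{\kappa t}z,\qquad X=x.
\end{aligned}
\end{equation}
We denote by $\Gamma_\flat=-2(T-T')(Z-Z')+|X-X'|^2$ its squared distance. The two-point function of the massless vacuum is $\Lambda_\flat=(4\pi^2\Gamma_{\flat,+})^{-1}$.

\subsection{The scaling limit of the state}
The limit $A$ need not be Hadamard. The next lemma shows that its finite energy is an adequate substitute. Let $\Phi^0$ be the field of any Hadamard state on the diamond containing our box. We set $A^0_z=\p_z\Phi^0$ and $A_z=A_\mu\p_z^\mu$.

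\begin{lemma}\label{lem:comp}
There is $c>0$ such that for all test functions $f$ supported where $\chi=1$,
\[
\big|\,\|A_z[f]\|-\|A^0_z[f]\|\,\big|\le c\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Write $\p_z=\sum_{a=0}^3c^ae_a$. Applying Prop.~\ref{prop:lim} (4) and Prop.~\ref{prop:id} to the functions $\chi c^a$, we see that $\Pi_-\chi A_z$ and $\Pi_-\chi A^0_z$ are in $L^2$. Let $f_\pm=\chi\Pi_\pm f$. As in the proof of Prop.~\ref{prop:lim}, the four vectors
\[
A_z[f_+],\qquad A_z[\overline{f_-}],\qquad A^0_z[f_+],\qquad A^0_z[\overline{f_-}]
\]
have norm $O(\|f\|_{L^2})$. By Prop.~\ref{prop:lim} (3) the two fields have the same commutator, so
\[
\|A_z[f_-]\|^2-\|A^0_z[f_-]\|^2=\|A_z[\overline{f_-}]\|^2-\|A^0_z[\overline{f_-}]\|^2=O(\|f\|^2_{L^2}).
\]
Since $|a-b|^2\le|a^2-b^2|$ for $a,b\ge0$, the norms of $A_z[f_-]$ and $A^0_z[f_-]$ differ by $O(\|f\|_{L^2})$. The lemma follows from $f=f_++f_-$.
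\end{proof}

Let $\cV$ be a small, fixed neighbourhood of the origin. For $f\in\coinf(\cV)$ we set $f_\epsilon=(\ell\tau)^{-1}f\circ\Xi_\epsilon^{-1}$.

\begin{lemma}\label{lem:scal}
For $f,h\in\coinf(\cV)$,
\[
\lim_{\epsilon\to0}\big\langle A_z[f_\epsilon],A_z[h_\epsilon]\big\rangle=\iint\overline{f(y)}\,h(y')\,\p_z\p_{z'}\Lambda_\flat(y,y')\,dy\,dy'.
\]
\end{lemma}

\begin{proof}
By polarization we can take $h=f$. The Jacobian of $\Xi_\epsilon$ is $\ell^4$, so $\|f_\epsilon\|_{L^2}=\epsilon\|f\|_{L^2}\to0$. By Lemma \ref{lem:comp} we may therefore replace $A_z$ by $A^0_z$. If $\Lambda^0$ is the two-point function of $\Phi^0$, a change of variables gives
\[
\|A_z^0[f_\epsilon]\|^2=\iint\overline{f(y)}f(y')\,\p_z\p_{z'}\big(\ell^2\Lambda^0(\Xi_\epsilon y,\Xi_\epsilon y')\big)\,dy\,dy'.
\]
We insert \eqref{eq:Had}. By uniqueness of geodesics in a convex chart, $\ell^{-2}\Gamma(\Xi_\epsilon y,\Xi_\epsilon y')$ and $U(\Xi_\epsilon y,\Xi_\epsilon y')$ are the functions $\Gamma$ and $U$ of the metric $g_\epsilon$ on $\cV$. By \eqref{eq:Pen} they converge in $C^\infty$ to $\Gamma_\flat$ and $1$. Hence the first term of $\sing$ converges to $\Lambda_\flat$ in the sense of distributions. The maps $\Xi_\epsilon$ are uniformly bounded, so the terms containing $V$ and $W$ contribute $O(\ell^2(1+|\log\ell|))$.
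\end{proof}

\subsection{Proof of Prop.~\ref{prop:Unruh}}
Suppose that $\one_{(-\infty,-m)}(H)A=0$ on $\rr\times\cE$. We fix a small $s_0>0$. Let $\cP$ be the set of restrictions to $(-s_0,s_0)$ of the functions $\int e^{\ii s\sigma}d\mu(\sigma)$, where $\mu$ is a finite positive measure on $[-m,\infty)$. If a sequence in $\cP$ converges pointwise to a continuous function, then the corresponding measures are tight, by the proof of L\'evy's continuity theorem. Hence the limit is in $\cP$.

Let $f$ be supported in $\{F>0\}$ and close enough to the origin that the translates $f^s=f(t-s,x,z)$, $|s|<s_0$, are supported in $\cV$. Then $f_\epsilon$ is supported in $\rr\times\cE$, and
\[
\big\langle A_z[f_\epsilon],A_z[(f^s)_\epsilon]\big\rangle=\big\langle A_z[f_\epsilon],e^{\ii s\tau H}A_z[f_\epsilon]\big\rangle.
\]
Since $\tau\le1$, this function of $s$ belongs to $\cP$. By Lemma \ref{lem:scal}, so does
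\[
s\mapsto\iint\overline{f(y)}\,f^s(y')\,\p_z\p_{z'}\Lambda_\flat(y,y')\,dy\,dy'.
\]

We now take $f=\gamma(t)\psi_j(x,z)$, where $\gamma\neq0$ is a real test function and $\psi_j$ tends to the Dirac mass at a point $(x,z)$ with $F>0$. The orbit of $\p_t$ through this point is timelike for $g_\flat$, so $\p_z\p_{z'}\Lambda_\flat$ can be restricted to it. The restriction is $K(t'-t+\ii0)$, where $K$ is computed from \eqref{eq:flat} and
\[
\p_z\p_{z'}\Gamma_\flat^{-1}=-8\,(\p_zZ)(\p_{z'}Z')\,(T-T')^2\,\Gamma_\flat^{-3}.
\]
On the orbit, with $s=t'-t$, we find
\[
\begin{aligned}
&\text{(a)}\quad\Gamma_\flat=-2\kappa x_1s^2-\frac{\kappa^2s^4}{12},&&K(s)=\frac{2}{\pi^2s^4\,(2\kappa x_1+\kappa^2s^2/12)^3},\\
&\text{(b)}\quad\Gamma_\flat=-\frac{8z}{\kappa}\sinh^2\frac{\kappa s}2,&&K(s)=\frac{\kappa}{64\pi^2z^3\sinh^4(\kappa s/2)}.
\end{aligned}
\]
Letting $j\to\infty$, we conclude that the restriction to $(-s_0,s_0)$ of
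\[
K_\gamma(s)=\iint\gamma(t)\gamma(t')K(s+t'-t+\ii0)\,dt\,dt'
\]
belongs to $\cP$.

In both cases $K$ is holomorphic in a strip $0<\operatorname{Im}s<s_1$ and has a pole at $\ii s_1$. Explicitly, $s_1=(24x_1/\kappa)^{1/2}$ in case (a), and $s_1=2\pi/|\kappa|$ in case (b). Thus $K_\gamma$ is holomorphic in this strip and continuous up to $\rr$. The same is true of $\int e^{\ii s\sigma}d\mu(\sigma)$ when $\mu$ is a finite measure on $[-m,\infty)$. Two such functions which agree on a real interval agree on all of $\rr$. Hence the Fourier transform $|\hat\gamma|^2\hat K$ of $K_\gamma$ vanishes on $(-\infty,-m)$.

Here $\hat K$, the Fourier transform of $K(\cdot+\ii0)$, is continuous and polynomially bounded, because $K$ is integrable away from $s=0$. The zeros of $\hat\gamma$ are isolated. Therefore $\hat K$ is supported in $[-m,\infty)$, and $K$ extends holomorphically to the upper half-plane. This contradicts the pole at $\ii s_1$. \qed

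\section{Proofs of the main results}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $A$ be given by Prop.~\ref{prop:lim}. If the lower limit in the theorem were zero, the conclusion of Prop.~\ref{prop:spec} would contradict Prop.~\ref{prop:Unruh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that solutions $(M_n,g_n,\omega_n)$ of \eqref{eq:SEE} converge to $(M_0,g_0)$. By the weak energy condition,
\[
8\pi\hbar\,\rho_n\le\Ein(g_n)(e_0,e_0),
\]
and the right hand side converges locally uniformly. Hence \eqref{eq:major} holds with
\[
\varrho=(8\pi\hbar)^{-1}\,|\Ein(g_0)(e_0,e_0)|.
\]
By $\af$ we have $\varrho=O(|x|^{-2-\delta})$, so $R^{-1}\int_{R<|x|<2R}\varrho\,dx=O(R^{-\delta})$. This contradicts Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\cO_n$ be relatively compact open sets exhausting $M_0$. If the corollary were false, for each $n$ there would be a solution containing $\cO_n$, with acausal slices, such that $\|g_n-g_0\|_{C^n(\cO_n)}<1/n$. These solutions would converge to $(M_0,g_0)$, contradicting Theorem \ref{thm2}.
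\end{proof}

\appendix
\section{}\label{app}

\subsection{Proof of Lemma \ref{lem:Q}}\label{appQ}
Let us call a quantity \emph{controlled} if it is bounded, and Lipschitz as a function of $g\in C^k$ near $g_*$, with constants $O(\langle m\rangle^k)$, for some $k$. The frame $e_a$ and the tensor $C$ are controlled in each $C^j$ norm. So are $\Gamma$, $U$ and $V$: they are obtained by solving the geodesic and transport equations, and $V$ is a polynomial in $m^2$. By \eqref{eq:Q} it suffices to show that $\langle\sigma\rangle^2\widehat Z_a(\sigma)$ is controlled, uniformly in $\sigma\le0$. We write
\[
Z=\sing+E,\qquad E=\tfrac12\big(\ii G-\sing+\sing^{\rm t}\big).
\]

On a line $w={\rm const}$ we have $\Gamma=-(s-s')^2\gamma$, with $\gamma$ smooth, positive and controlled. Hence on this line
\[
(e_a\otimes e_a)\sing=a_1\,(s-s'-\ii0)^{-6}+a_2\log(s-s'-\ii0),
\]
with $a_1,a_2$ smooth and controlled. For $u=(\lambda-\ii0)^{-6}$ and $u=\log(\lambda-\ii0)$, the tempered distribution $\int e^{\ii\sigma\lambda}u(\lambda)\,d\lambda$ is supported in $\{\sigma\ge0\}$. The contribution of $\sing$ to $\widehat Z_a$ is a sum of convolutions of these two distributions with controlled Schwartz functions. It therefore satisfies the required bound for $\sigma\le0$.

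Next, $-\ii(\sing-\sing^{\rm t})$ is the truncated Hadamard series of $G$. Thus $E$ is a linear combination of the remainders in the Hadamard expansions of the advanced and retarded propagators, see \cite[Ch.~2]{BGP}. Each remainder solves $Pu=r$ with vanishing Cauchy data. The source $r$ is supported in a solid light cone, where it equals a controlled smooth function times $\Gamma^N$, $N$ being the order of truncation. For $N$ large, $r$ is controlled in as high a $C^j$ norm, jointly in both points, as we need.

The constant in the basic energy estimate for $P$ is independent of $m\ge0$, and higher order estimates cost only powers of $\langle m\rangle$. Applying them to $u$, and to the difference of the remainders for two metrics, we find that $E$ is controlled in $C^4$. Two integrations by parts in $s$ give the required bound for its contribution to $\widehat Z_a$. \qed

\subsection{Proof of Lemma \ref{lem:Rel}}\label{appR}
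For large $r=|x|$ we write \eqref{eq:ell} as $Lu=\lambda u$, with $\lambda=\sigma^2-m^2>0$. The operator $L$ is a formally selfadjoint magnetic Schr\"odinger operator, and the coefficients of $L+\Delta$ satisfy the estimates in $\af$.

By the theorem of Ikebe and Uchiyama \cite{IU} on long-range perturbations of the Laplacian, a solution of such an equation which is square integrable near infinity vanishes near infinity. By Aronszajn's unique continuation theorem \cite{Ar} it then vanishes on the connected set $\cE$. It thus suffices to show that $u$ is square integrable near infinity. We do this by a Morawetz type estimate.

Let $e=|u|^2+|\nabla u|^2$. By the hypothesis and interior elliptic estimates, there are $R_j\to\infty$ such that
\[
\varepsilon_j=R_j^{-1}\int_{7R_j/5<r<8R_j/5}e\,dx\to0.
\]
For $0<\nu\le1$ let $h(r)=\int_0^r(1+\nu s)^{-1-\delta/2}\,ds$. This function is bounded, and uniformly in $\nu$ and $r\ge1$,
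\begin{equation}\label{eq:h}
rh'\le h\le r,\qquad h\le c\,r^{1+\delta/2}h',\qquad|h''|+|h'''|\le c\,r^{-1}h'.
\end{equation}
We fix a large $R_*$. Let $\psi_j\ge0$ be a radial cutoff equal to $1$ for $2R_*\le r\le7R_j/5$ and supported in $R_*\le r\le8R_j/5$. We choose it independent of $j$ near its inner edge, and with derivatives $O(R_j^{-1})$ near its outer edge.

Let $f=\psi_jh$ and $X=f\p_r+\frac12\dv(f\p_r)$. Since $X$ is skew-symmetric, $(u|[L,X]u)=0$. On the other hand,
\[
(u|[-\Delta,X]u)=\int\Big(2f'|\p_ru|^2+\frac{2f}r|\nabla_\perp u|^2-\frac12\Big(f'''+\frac{4f''}r\Big)|u|^2\Big)dx,
\]
where $\nabla_\perp$ is the angular part of the gradient. The contribution of $L+\Delta$ is bounded by
\[
c\int\Big(r^{-1-\delta}|f|+r^{-\delta}\big(|f'|+|f''|+|f'''|\big)\Big)e\,dx.
\]
Using \eqref{eq:h} we obtain $\int\psi_jh'|\nabla u|^2\,dx\le B_j$, where
\[
B_j=c(R_*)+c(\nu)\varepsilon_j+cR_*^{-\delta/2}\int\psi_jh'e\,dx,
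\]
and only $c(\nu)$ depends on $\nu$. Pairing the equation with $\psi_jh'u$ gives in the same way
\[
\lambda\int\psi_jh'|u|^2\,dx\le\int\psi_jh'|\nabla u|^2\,dx+B_j,
\]
after enlarging the constants. For $R_*$ large the last term of $B_j$ can be absorbed. Letting $j\to\infty$ we get $\int_{r>2R_*}h'e\,dx\le c'$, with $c'$ independent of $\nu$. Since $h'\to1$ as $\nu\to0$, $u$ is square integrable near infinity. \qed

\end{document}
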